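\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Ca}[Th]{Corollary}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Problem}[Th]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\operatorname{Y}}
\newcommand{\LIP}{\operatorname{LIP}}

\title{Lipschitz test functions on $\R^3$ are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In the Ambrosio--Reshetnyak approach, a map into a pointed metric space $(\Y,\underline y)$ is examined through the Banach space $\LIP(\Y,\underline y)$ of scalar Lipschitz functions. We prove that, for every separable $\Y$, this space is isometric to a $1$-complemented subspace of $\LIP(\R^3,0)$. For $n\ge3$ we show that the Lipschitz-free space over $\R^n$ has no finite cotype, that every finite metric space embeds almost isometrically into the Wasserstein space $\mathcal P_1(\R^n)$, and that the spaces $\LIP(\R^n,0)$ are mutually isomorphic and fail the approximation property. The same construction gives a compact doubling subset of Hilbert space in which bounded variation cannot be tested by Lipschitz post-compositions.
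\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

L.~Ambrosio \cite{Amb} and Yu.~G.~Reshetnyak \cite{Re} defined $BV$ and Sobolev maps $u$ into a metric space $\Y$ by two conditions. The compositions $h\circ u$ with $1$-Lipschitz functions must be regular, and their gradients must have a common majorant. A.~I.~Tyulenev \cite{T} recently proved that the second condition is redundant for Sobolev maps with $p>1$ on complete doubling spaces with a Poincar\'e inequality. R.~D.~Oleinik \cite{O} obtained this independently, and also proved it for arbitrary sources when $\Y$ has finite Hausdorff dimension. For $BV$ maps the picture is much less clear, see problem (P2) in \cite{T}.

These theorems concern the operator $h\mapsto h\circ u$ on the Banach space $\LIP(\Y,\underline y)$ of test functions, and each rests on some form of finite dimensionality. The \textit{main goal} of this paper is to find out how much of the finite dimensionality of $\Y$ is visible in the space of test functions itself. From dimension three on, none of it is.

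\subsection{Statement of the problem}
Let $\F(\Y)$ be the Lipschitz-free space over $\Y$, the canonical predual of $\LIP(\Y,\underline y)$. If $\Y$ is a line or a tree, then $\F(\Y)$ is an $L_1$-space \cite{God}. It then has cotype $2$, its dual has the approximation property, and Grothendieck's theorem holds: every operator $\F(\Y)\to l_2$ is absolutely summing.

\begin{Problem}\label{P1}
Does any of this survive for $\Y=\R^n$? In particular, does $\F(\R^n)$ have finite cotype, and does the isomorphism type of $\LIP(\R^n,0)$ depend on $n$?
\end{Problem}

This is tied to the $BV$ case of the post-composition criterion. Say that $\Y$ \textit{catches jumps} if a map $u:[0,1]\to\Y$ has bounded variation whenever $h\circ u$ does for every Lipschitz $h$. For step maps, this asks that a weakly unconditionally Cauchy series $\sum_k(\delta_{y_{k+1}}-\delta_{y_k})$ in $\F(\Y)$ converge absolutely. For $\Y\subset l_2$ it would follow from Grothendieck's theorem for $\F(\Y)$, applied to the linear extension of the inclusion. So the following is a natural $BV$ counterpart of Oleinik's theorem.

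\begin{Problem}\label{P2}
Does every compact doubling subset of $l_2$ catch jumps?
\end{Problem}

\subsection{Previous results}
The \textit{first line of work} begins with J.~Bourgain \cite{B}. He showed that all finite metric spaces embed with bounded distortion into the Wasserstein space $\mathcal P_1(l_1)$, and he raised the cotype question for the plane. A.~Naor and G.~Schechtman \cite{NS}, building on S.~V.~Kislyakov \cite{K}, proved that $\F(\R^2)$ does not embed into $L_1$. On the other hand, $\F(\R^n)$ is weakly sequentially complete, so it contains no copy of $c_0$ \cite{CDW}. The closest result to ours is due to A.~Andoni, A.~Naor and O.~Neiman \cite{ANN}.

\begin{Prop}[\cite{ANN}]
Given $p\in(1,\infty)$ and $\epsilon>0$, for every finite metric space $(M,d)$ the space $(M,d^{1/p})$ embeds into $\mathcal P_p(\R^3)$ with distortion at most $1+\epsilon$.
\end{Prop}

The case $p=1$ was left open there. Isomorphisms between spaces of Lipschitz functions are studied in \cite{CCD}. To my knowledge, the two particular questions in Problem \ref{P1} had not been settled for any $n\ge2$.

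The \textit{second line of work} concerns jumps. For continuous curves the post-composition criterion holds in every target \cite{OT}. D.~M.~Stolyarov and A.~I.~Tyulenev \cite{ST} showed that $l_2$, infinite trees and Laakso-type spaces do not catch jumps, see also \cite{S}. Those examples are either not doubling or not bi-Lipschitz embeddable into $l_2$.

\subsection{Main results and ideas}
We say that a Banach space $A$ \textit{factors through} $B$ \textit{with constant} $c$ if there are linear operators $E:A\to B$ and $R:B\to A$ with $RE=\operatorname{id}$ and $\|E\|\|R\|\le c$. The \textit{first main result} is the following.

\begin{Th}\label{Th1}
For every finite pointed metric space $(M,d,\underline v)$ and every $\epsilon>0$, the space $\LIP(M,\underline v)$ factors through $\LIP(\R^3,0)$ with constant $1+\epsilon$. Moreover, the functions $Ea$ vanish outside $(0,1)^3$, and $RF(v)=\int F\,d\sigma_v$, where the $\sigma_v$ are finite signed measures on $[0,1]^3$ of total mass zero.
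\end{Th}

\begin{Ca}\label{Ca1}
Let $n\ge3$ and $\epsilon>0$.
\begin{itemize}
\item[(1)] Every finite metric space embeds into $\mathcal P_1(\R^n)$ with distortion at most $1+\epsilon$.
\item[(2)] Every finite-dimensional normed space factors through $\F(\R^n)$ with constant $1+\epsilon$. Neither $\F(\R^n)$ nor $C^1([0,1]^n)^*$ has finite cotype.
\end{itemize}
\end{Ca}

The \textit{second main result} identifies the space of test functions.

\begin{Th}\label{Th2}
\begin{itemize}
\item[(1)] The dual of every separable Banach space is isometric to a $1$-complemented subspace of $\LIP(\R^3,0)$. In particular, this applies to $\LIP(\Y,\underline y)$ for every separable metric space $\Y$.
\item[(2)] If a separable metric space $\Y$ contains a bi-Lipschitz copy of $[0,1]^3$, then $\LIP(\Y,\underline y)$ is isomorphic to $\LIP(\R^3,0)$ and fails the approximation property.
\end{itemize}
\end{Th}

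Thus all separable Banach spaces of dimension at least three, finite or infinite, have the same space of test functions up to isomorphism. The \textit{third main result} answers Problem \ref{P2}.

\begin{Th}\label{Th3}
There are a compact doubling set $\Y\subset l_2$ and a map $u:[0,1]\to\Y$ of infinite variation such that $h\circ u$ has bounded variation for every Lipschitz function $h:\Y\to\R$.
\end{Th}

The proofs rest on the following ideas.
\begin{itemize}
\item[(I.1)] We label points of a vertical segment by elements of $M$. Points with equal labels are joined by straight, periodically repeated wires. Three coordinate directions are enough to keep different labels apart.
\item[(I.2)] Suppose a Lipschitz function, minus its linear part, is not almost constant on the wires of direction $i$. Then the energy of its $i$th partial derivative is larger on small cubes placed along these wires. We repeat the construction inside these cubes.
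\item[(I.3)] A gain in one direction may cost energy in another. We let the proportions of the construction in a cube depend on the history of that cube, so that gains always outweigh earlier losses. Since the energies are bounded, there is a stage at which all wires are almost rigid.
\item[(I.4)] A separation argument produces one random stage that serves all Lipschitz functions. This gives the linear operator $R$.
\end{itemize}

Energy increments of this kind are standard in quantitative differentiation. The device of crossing strips of very different widths, made rigid by maximizing partial derivatives in lexicographic order, is also not mine. I recall it from a recent counterexample to the Lang--Plaut problem \cite{LP}, which I believe appeared in a 2026 preprint of OpenAI. I could not consult that text, and nothing below relies on it. The set in Theorem \ref{Th3} has no bi-Lipschitz embedding into any $\R^n$, but I claim no novelty for that consequence. The contribution here is the three-directional wiring inside Euclidean space together with (I.3) and (I.4). The passage from Theorem \ref{Th1} to Theorem \ref{Th2} follows an argument of W.~B.~Johnson \cite{J}.

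\subsection{Open problems}
\begin{itemize}
\item[(P1)] The case $n=2$, for which Bourgain posed his question, is not settled here. In the plane, wires of different directions would cross.
\item[(P2)] The operator $R$ in the proof of Theorem \ref{Th2} is defined by an ultralimit. Are the preduals $\F(\R^n)$, $n\ge3$, isomorphic?
\item[(P3)] Is there a geometric description of the doubling spaces that catch jumps?
\end{itemize}

\section{Preliminaries}

\subsection{Lipschitz functions and free spaces}
We write $L_h$ for the Lipschitz constant of $h$. The space $\LIP(\Y,\underline y)$ consists of the real Lipschitz functions vanishing at $\underline y$, with norm $L_h$. Up to isometry it does not depend on $\underline y$. The closed span of the evaluations $\delta_y$ in its dual is $\F(\Y)$, and $\F(\Y)^*=\LIP(\Y,\underline y)$. By McShane's extension lemma, $\F(M)$ is a subspace of $\F(\Y)$ whenever $\underline y\in M\subset\Y$.

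A compactly supported finite signed measure $\sigma$ on $\R^n$ of total mass zero belongs to $\F(\R^n)$, with norm $\sup\{\int F\,d\sigma:L_F\le1\}$. By Kantorovich duality, the distance between two probability measures in $\mathcal P_1(\R^n)$ is this norm of their difference.

\begin{Lm}\label{Lm.GK}
Given $\epsilon>0$, every finite-dimensional normed space $V$ factors through $\F(M)$ with constant $1+\epsilon$, for some finite set $M\subset V$ containing $0$.
\end{Lm}
\begin{proof}
By the lifting theorem of Godefroy and Kalton \cite{GK}, the norm-one operator $\beta:\F(V)\to V$, $\beta\delta_v=v$, has a linear isometric right inverse $j$. Choose an operator $j'$ with $\|j-j'\|\le\eta<1$ whose range lies in $\F(M)$ for some finite $M$. Then $j'(\beta j')^{-1}$ and $\beta$ give a factorization with constant $(1+\eta)/(1-\eta)$.
\end{proof}

A metric space is \textit{doubling with constant} $D$ if every $t/2$-separated subset of a ball of radius $t$ has at most $D$ points. This property passes to subsets.

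\subsection{Two elementary estimates}
All cubes are closed and have sides parallel to the axes. The letter $H$ denotes a finite-dimensional Euclidean space. The \textit{oscillation} of a map on a set is the diameter of the image of that set.

\begin{Lm}\label{Lm.row}
Let $G:\R^3\to H$ be $2$-Lipschitz, and let $q_1,\dots,q_n$ be a row of consecutive cubes of side $\tau$ in the direction $e_i$. Then the oscillation of $G$ on their union is at most
\[
\tau\sum_{j=1}^n\Bigl|\fint_{q_j}\partial_iG\Bigr|+8\tau .
\]
\end{Lm}
\begin{proof}
The means of $G$ over the two faces of $q_j$ orthogonal to $e_i$ differ by $\tau\fint_{q_j}\partial_iG$. Each value of $G$ on $q_j$ is within $2\sqrt3\tau$ of both means.
\end{proof}

\begin{Lm}\label{Lm.cube}
Let $v,w$ be independent uniform points of $\{0,1\}^N\subset l_2$. Then $\E|v-w|\ge\sqrt N/2$, and $\E|g(v)-g(w)|\le4N^{1/4}L_g$ for every $g:\{0,1\}^N\to\R$.
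\end{Lm}
\begin{proof}
The first claim follows from $|v-w|\ge|v-w|^2/\sqrt N$. For the second, assume that $L_g\le1$ and that $0$ is a median of $g$. Let $f$ be the Hamming distance to $\{g\le0\}$. Its variance is at most $N/4$ by the Efron--Stein inequality, and it vanishes on at least half of the cube. Hence $\E f\le\sqrt{N/2}$ and $\E g_+\le\E\sqrt f\le N^{1/4}$. The same bound holds for $g_-$.
\end{proof}

\section{Main technical tools}\label{S3}

In this section and the next, the following data are fixed:
\begin{itemize}
\item[(D.1)] a set $M=\{1,\dots,m\}$ and \textit{labels} $v_1,\dots,v_K\in M$, among which every element of $M$ occurs; we put $v_{K+1}:=v_1$;
\item[(D.2)] integer \textit{heights} $1=z_1<\dots<z_{K+1}$ with $z_{k+1}-z_k\ge3$;
\item[(D.3)] an integer $W_0\ge1$.
\end{itemize}

\subsection{The model block}
A block depends on two integers $W_1,W_2\ge W_0$ and a size $\Lambda$. We put
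\[
P_1:=4W_1,\qquad P_2:=2mW_2,\qquad P_3:=z_{K+1}-1.
\]
The size $\Lambda$ is a positive multiple of $P_1P_2P_3$, and $\tau:=1/\Lambda$. The \textit{block} is the cube $Q^*:=[-2W_0,\Lambda+2W_0]^3$. Its \textit{core} $Q^\circ:=[0,\Lambda]^3$ is tiled by \textit{cells}, which are translates of $[0,P_1]\times[0,P_2]\times[0,P_3]$. We describe objects in this cell and copy them to all other cells. Let
\[
I:=[0,W_1],\qquad I':=[2W_1,3W_1],\qquad J_v:=[(2v-2)W_2,(2v-1)W_2],\quad v\in M.
\]
For $1\le k\le K$ and $v\in M$ we consider the following \textit{wires} and \textit{boxes}.
\[
\begin{array}{c|l|l}
\text{type}&\text{wires}&\text{boxes}\\ \hline
1&[0,P_1]\times\{y\}\times\{z_k\},\quad y\in J_{v_k}&[0,P_1]\times J_{v_k}\times[z_k,z_k+\tau]\\
2&\{x\}\times[0,P_2]\times\{z_k\},\quad x\in I'&I'\times[0,P_2]\times[z_k-\tau,z_k]\\
3&\{x\}\times\{y\}\times[0,P_3],\quad x\in I,\ y\in J_v&I\times J_v\times[0,P_3]
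\end{array}
\]
A \textit{random wire} of type $i$ is obtained by choosing uniformly the cell, then the index $k$ or $v$, and then the free coordinates.

Let $\Sigma_i$ be the union of all boxes of type $i$. Divide the core into grid cubes of side $\tau$. For $i=1,2$, the \textit{children of type $i$} are the grid cubes contained in $\Sigma_i$. The \textit{children of type $3$} are the grid cubes contained in $\Sigma_3$ and not in $\Sigma_1$. The three families are disjoint. The proportion of grid cubes of $\Sigma_3$ that we have omitted is at most $K\tau$.

Finally, choose a cell and $(s_1,s_2)\in[0,1]^2$ uniformly at random. The \textit{probes} are the points of that cell with coordinates
\[
p_k:=\bigl((2+s_1)W_1,\ s_2W_2,\ z_k\bigr),\qquad 1\le k\le K.
\]
They lie on one vertical line. Their heights are integers, so no probe is interior to a child.

\subsection{Encoding a function on $M$}
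Given $a:M\to H$, we define continuous functions $\alpha$, $c$, $b$ on $\R$, with periods $P_1$, $P_2$, $P_3$ respectively. We prescribe
\[
\alpha=0\text{ on }I,\qquad \alpha=1\text{ on }I',\qquad c=a(v)\text{ on }J_v,\qquad b=a(v_k)\text{ on }[z_k-1,z_k+1],
\]
and interpolate affinely in between. With $\chi:=(1-\operatorname{dist}(\cdot,Q^\circ)/W_0)_+$, we put
\begin{equation}\label{eq.phi}
\varphi^a(x,y,z):=\chi(x,y,z)\bigl(\alpha(x)b(z)+(1-\alpha(x))c(y)\bigr).
\end{equation}
We also write
\[
\lambda(a):=\max_{1\le k\le K}\frac{|a(v_{k+1})-a(v_k)|}{z_{k+1}-z_k-2}+\frac{5\|a\|_\infty}{W_0}.
\]

\begin{Lm}\label{Lm.phi}
The map $\varphi^a$ is linear in $a$, is bounded by $\|a\|_\infty$, and is $\lambda(a)$-Lipschitz. Its support lies in $Q^*$ at distance at least $W_0$ from $\partial Q^*$. It is constant on each child, and $\varphi^a(p_k)=a(v_k)$.
\end{Lm}
\begin{proof}
The first term of $\lambda(a)$ is $L_b$. The derivatives of $\alpha$, $c$ and $\chi$ contribute at most $2\|a\|_\infty/W_1$, $2\|a\|_\infty/W_2$ and $\|a\|_\infty/W_0$. On a box of type $1$ we have $b=c=a(v_k)$. On a box of type $2$ we have $\alpha=1$ and $b=a(v_k)$, and $p_k$ lies in such a box. On a box of type $3$ we have $\alpha=0$ and $c=a(v)$. The remaining claims are immediate from \eqref{eq.phi}.
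\end{proof}

\subsection{Gains and losses of energy}
Let $F:\R^3\to H$ be $1$-Lipschitz. For a cube $q$ put $\zeta_l(q):=\fint_q\partial_lF$. The map
\[
G(\xi):=F(\xi)-\sum_{l=1}^3\xi_l\,\zeta_l(Q^*)
\]
is $2$-Lipschitz. We use the following quantities:
\begin{itemize}
\item $D_i$ is the expected oscillation of $G$ on a random wire of type $i$;
\item $U_l:=|\zeta_l(Q^*)|^2$, and $U_l^i$ is the average of $|\zeta_l(q)|^2$ over the children $q$ of type $i$;
\item $\Delta:=\E\max\{|G(p_k)-G(p_{k'})|:v_k=v_{k'}\}$.
\end{itemize}
Here and below, $k,k'$ in such maxima range over $1,\dots,K$. The energies $U_l$ and $U_l^i$ lie in $[0,1]$. By $o(1)$ we denote a quantity that tends to zero as $\Lambda\to\infty$ for fixed $W_1,W_2$, uniformly in $F$ and $H$.

\begin{Lm}\label{Lm.energy}
There is a constant $C$, depending only on $K$ and $P_3$, such that
\begin{align}
\Delta&\le2K^3(D_1+D_2+D_3),\label{eq.read}\\
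U_i^i&\ge U_i+(D_i/P_i)^2-o(1),\qquad i=1,2,3,\label{eq.gain}\\
U_1^i&\ge U_1-C(D_1+W_2)/W_1-o(1),\qquad i=2,3,\label{eq.loss1}\\
U_2^3&\ge U_2-C(1+D_1+D_2)/\sqrt{W_2}-o(1).\label{eq.loss2}
\end{align}
\end{Lm}
\begin{proof}
\textit{Step 1.} Let $v_k=v_{k'}=v$. Put $x=s_1W_1$, $x'=x+2W_1$ and $y=(2v-2+s_2)W_2$. The path
\[
p_k\to(x',y,z_k)\to(x,y,z_k)\to(x,y,z_{k'})\to(x',y,z_{k'})\to p_{k'}
\]
runs along wires of types $2,1,3,1,2$. Each of them is distributed as a random wire conditioned on its index, an event of probability at least $1/K$. Hence $\E|G(p_k)-G(p_{k'})|\le2K(D_1+D_2+D_3)$. Summing over $k,k'$ gives \eqref{eq.read}.

\textit{Step 2.} Put $\mu_{l,i}:=\fint_{\Sigma_i}\partial_lG$. Let $V_{l,i}$ be the average of $|\fint_q\partial_lG|^2$ over all grid cubes $q\subset\Sigma_i$. We square the identity $\zeta_l(q)=\zeta_l(Q^*)+\fint_q\partial_lG$ and average. This gives
\begin{equation}\label{eq.square}
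U_l^i\ge U_l+V_{l,i}-2|\mu_{l,i}|-o(1),
\end{equation}
where $o(1)$ accounts for the omitted cubes of $\Sigma_3$.

\textit{Step 3.} A random wire of type $i$ lies in a uniformly chosen row of $P_i/\tau$ grid cubes of $\Sigma_i$ that crosses a cell. Lemma \ref{Lm.row} and the Cauchy--Schwarz inequality give
\[
D_i\le P_i\sqrt{V_{i,i}}+8\tau.
\]
To obtain \eqref{eq.gain}, it remains to check that $\mu_{i,i}=o(1)$.

For $\xi$ in the face $\{\xi_i=0\}$ of the core, put $f(\xi):=(F(\xi+\Lambda e_i)-F(\xi))/\Lambda$. This map is $2/\Lambda$-Lipschitz, and its mean over the face is $\zeta_i(Q^\circ)$. The set $\Sigma_i$ is a cylinder in the direction $e_i$, and $\fint_{\Sigma_i}\partial_iF$ is the mean of $f$ over its base. The base meets the face of each adjacent cell in the same area. So the two means differ by at most $2(P_1+P_2+P_3)/\Lambda$. Since also $\zeta_i(Q^\circ)-\zeta_i(Q^*)=o(1)$, we get $\mu_{i,i}=o(1)$.

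\textit{Step 4.} For $i=2,3$, the boxes of type $i$ are fibred by segments of length $W_1$ parallel to $e_1$. Such a segment can be translated into any wire of type $1$ of the same cell by a vector of length at most $P_2+P_3$. The increment of $G$ along it is therefore at most the oscillation on that wire plus $4(P_2+P_3)$. Averaging, we get
\[
|\mu_{1,i}|\le\frac{D_1+4(P_2+P_3)}{W_1}.
\]
As $P_2\le2KW_2$, estimate \eqref{eq.loss1} follows from \eqref{eq.square}.

\textit{Step 5.} The boxes of type $3$ are fibred by segments $\{x\}\times J_v\times\{z\}$. Fix $k$ with $v_k=v$. Choose $y$ and $y'$ uniformly in the initial and final subintervals of $J_v$ of length $\sqrt{W_2}$, and choose $x'$ uniformly in $I'$. The ends of our segment are within $\sqrt{W_2}+P_3$ of the ends of the path
\[
(x,y,z_k)\to(x',y,z_k)\to(x',y',z_k)\to(x,y',z_k).
\]
This path runs along wires of types $1,2,1$. In a random cell, each of the two wires of type $1$ is a random wire conditioned on an event of probability $1/(K\sqrt{W_2})$. For the wire of type $2$ the probability is $1/K$. Hence
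\[
|\mu_{2,3}|\le\frac{4(\sqrt{W_2}+P_3)+2K\sqrt{W_2}\,D_1+KD_2}{W_2}.
\]
Together with \eqref{eq.square}, this gives \eqref{eq.loss2}.
\end{proof}

\section{Tracking energies along a tree of blocks}

A \textit{tree of blocks} is a finite family $\mathcal Q$ of cubes with the following structure. Each $Q\in\mathcal Q$ is identified with a model block, having its own parameters $W_1,W_2,\Lambda$, by a homothety $\theta_Q:Q^*\to Q$ of ratio $r_Q>0$. Children and probes are transported to $Q$ by $\theta_Q$. The cube $[0,1]^3$ belongs to $\mathcal Q$, and every other cube of $\mathcal Q$ is a child of a cube of $\mathcal Q$.

Given a probability distribution on $\mathcal Q$, choose a random $Q$ and random probes $p_k$ in it. Then $p_k=p_1+r_Q(z_k-z_1)e_3$. For a Lipschitz map $F$ we put
\begin{equation}\label{eq.g}
g_k[F]:=\frac{F(p_k)-F(p_1)}{r_Q}-(z_k-z_1)\fint_Q\partial_3F,\qquad1\le k\le K.
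\end{equation}
The next proposition is the key to all our results.

\begin{Prop}\label{Prop.key}
For every $\eta>0$ there are a tree of blocks $\mathcal Q$ and a probability distribution on it such that every Lipschitz function $F:\R^3\to\R$ satisfies
\[
\E\max\bigl\{|g_k[F]-g_{k'}[F]|:v_k=v_{k'}\bigr\}\le\eta L_F .
\]
\end{Prop}
\begin{proof}
\textit{Step 1. The parameters.} Put $\delta:=\min\{1,\eta/(6K^3)\}$ and $C':=3C+1$. For each pair $(W_1,W_2)$, fix $\Lambda$ so large that the terms $o(1)$ in Lemma \ref{Lm.energy} are at most $1/W_1$, $1/W_2$ and $\delta^2/(2P_i^2)$ for $i=1,2,3$.

Let $T:=\lceil2P_3^2/\delta^2\rceil$. There are integers $B_0,\dots,B_T\ge W_0$ and a number $\gamma_2>0$ such that
\begin{equation}\label{eq.B}
\frac{\delta^2}{2(2mB_t)^2}-\sum_{j<t}\frac{C'}{\sqrt{B_j}}\ge\gamma_2,\qquad0\le t\le T.
\end{equation}
Indeed, choose $B_T,B_{T-1},\dots,B_0$ in this order. Take $B_j$ so large that $C'/\sqrt{B_j}$ is at most $1/(T+1)$ times the first term of \eqref{eq.B} for every $t>j$.

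Let $B:=\max_tB_t$ and $S:=(T+1)(\lceil1/\gamma_2\rceil+1)$. In the same way we find integers $A_0,\dots,A_S\ge W_0$ and $\gamma_1>0$ such that
\begin{equation}\label{eq.A}
\frac{\delta^2}{2(4A_s)^2}-\sum_{j<s}\frac{C'B}{A_j}\ge\gamma_1,\qquad0\le s\le S.
\end{equation}
Finally, let $N_0:=(S+1)(\lceil1/\gamma_1\rceil+1)$.

\textit{Step 2. The tree.} Let $\omega$ be a word in the alphabet $\{1,2,3\}$. Denote by $t(\omega)$ the length of its longest suffix consisting of letters $3$. Denote by $s(\omega)$ the length of its longest suffix without the letter $1$. Put
\[
W_1(\omega):=A_{\min\{s(\omega),S\}},\qquad W_2(\omega):=B_{\min\{t(\omega),T\}}.
\]
Let $\Omega$ be the set of words of length at most $N_0$. We start with $\mathcal Q_\emptyset:=\{[0,1]^3\}$. For $\omega\in\Omega$, we identify each cube of $\mathcal Q_\omega$ with the block having parameters $W_1(\omega),W_2(\omega)$. We let $\mathcal Q_{\omega i}$ be the family of all children of type $i$ of these cubes. Our tree is $\mathcal Q:=\bigcup_{\omega\in\Omega}\mathcal Q_\omega$.

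\textit{Step 3. One move.} Let $F:\R^3\to H$ be $1$-Lipschitz. Apply Lemma \ref{Lm.energy} to the maps $r_Q^{-1}F\circ\theta_Q$ with $Q\in\mathcal Q_\omega$. Write $D_i(\omega)$ and $\Delta_\omega(F)$ for the averages of $D_i$ and $\Delta$ over these cubes. For words of length at most $N_0+1$, let $U_l(\omega)\in[0,1]$ be the average of $|\fint_Q\partial_lF|^2$ over $Q\in\mathcal Q_\omega$. All cubes of $\mathcal Q_\omega$ have the same number of children of type $i$. So the average of $U_l^i$ over $\mathcal Q_\omega$ is $U_l(\omega i)$.

Suppose that $i$ is the \textit{least} index with $D_i(\omega)>\delta$. We average \eqref{eq.gain}--\eqref{eq.loss2} and use Jensen's inequality. With the parameters of $\omega$, we obtain
\begin{align}
U_i(\omega i)&\ge U_i(\omega)+\delta^2/(2P_i^2),\label{eq.m1}\\
U_1(\omega i)&\ge U_1(\omega)-C'B/W_1\qquad\text{if }i\in\{2,3\},\label{eq.m2}\\
U_2(\omega i)&\ge U_2(\omega)-C'/\sqrt{W_2}\qquad\text{if }i=3.\label{eq.m3}
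\end{align}

\textit{Step 4. Some word is rigid.} We claim that some $\omega\in\Omega$ satisfies $D_i(\omega)\le\delta$ for all $i$. Assume the contrary. Start from the empty word and repeatedly append the least $i$ with $D_i(\omega)>\delta$. This produces a word of length $N_0+1$, and \eqref{eq.m1}--\eqref{eq.m3} hold at each move.

By \eqref{eq.m1}, each letter $3$ increases $U_3$ by at least $1/T$. So there are at most $T$ consecutive letters $3$.

Consider a maximal run of letters different from $1$. It consists of groups $3^t2$ with $0\le t\le T$, followed by at most $T$ letters $3$. During a group $3^t2$, the successive values of $W_2$ are $B_0,\dots,B_t$. By \eqref{eq.m3}, \eqref{eq.m1} and \eqref{eq.B}, the group increases $U_2$ by at least $\gamma_2$. Hence the run has at most $1/\gamma_2$ groups, and its length is at most $S$.

The whole word consists of groups formed by such a run, of length $0\le s\le S$, and a letter $1$, followed by one last run. During a group, the successive values of $W_1$ are $A_0,\dots,A_s$. By \eqref{eq.m2}, \eqref{eq.m1} and \eqref{eq.A}, the group increases $U_1$ by at least $\gamma_1$. Hence the word has length at most $(S+1)/\gamma_1+S\le N_0$, a contradiction.

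By \eqref{eq.read}, we have proved that
\begin{equation}\label{eq.min}
\min_{\omega\in\Omega}\Delta_\omega(F)\le\eta\qquad\text{for every $H$ and every $1$-Lipschitz }F:\R^3\to H.
\end{equation}

\textit{Step 5. One distribution for all functions.} Let $F_1,\dots,F_n$ be real $1$-Lipschitz functions, and let $\rho_j\ge0$ have sum $1$. The map $F:=(\sqrt{\rho_j}F_j)_{j=1}^n$ is $1$-Lipschitz. Since $\sum_j\rho_j|x_j|\le(\sum_j\rho_jx_j^2)^{1/2}$, we have
\[
\sum_j\rho_j\Delta_\omega(F_j)\le\Delta_\omega(F),\qquad\omega\in\Omega.
\]
Consider the convex hull in $\R^\Omega$ of the vectors $(\Delta_\omega(f))_{\omega\in\Omega}$, where $f$ ranges over the real $1$-Lipschitz functions. By \eqref{eq.min}, it misses the open orthant $(\eta,\infty)^\Omega$. A separating hyperplane gives a probability vector $(\pi_\omega)$ with $\sum_\omega\pi_\omega\Delta_\omega(f)\le\eta$ for all such $f$. Now choose $\omega$ with law $\pi$, and then $Q$ uniformly in $\mathcal Q_\omega$. The last inequality is the assertion of the proposition.
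\end{proof}

For a tree of blocks and $a:M\to H$, let $\varphi_Q^a:=r_Q\,\varphi^a\circ\theta_Q^{-1}$, where $\varphi^a$ is built with the parameters of $Q$. We define
\begin{equation}\label{eq.E}
Ea:=\sum_{Q\in\mathcal Q}\varphi^a_Q .
\end{equation}

\begin{Lm}\label{Lm.E}
The map $Ea$ is $\lambda(a)$-Lipschitz and vanishes outside $(0,1)^3$. For each $Q\in\mathcal Q$, it is constant on $\partial Q$, and for all probes in $Q$,
\[
g_k[Ea]=\frac{Ea(p_k)-Ea(p_1)}{r_Q}=a(v_k)-a(v_1).
\]
\end{Lm}
\begin{proof}
Two cubes of the tree are either nested or have disjoint interiors. Each $\varphi^a_Q$ is supported in the interior of $Q$ and is constant on every child of $Q$. So at almost every point at most one summand in \eqref{eq.E} has a nonzero differential. This gives the Lipschitz bound.

On $Q$, the summands belonging to ancestors of $Q$ are constant. Those belonging to descendants vanish on $\partial Q$ and at the probes. Hence $Ea$ is constant on $\partial Q$, which implies $\fint_Q\partial_3Ea=0$. The formula now follows from Lemma \ref{Lm.phi}.
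\end{proof}

\section{Proof of the first main result}

\begin{proof}[Proof of Theorem \ref{Th1}]
\textit{Step 1.} Fix $\eta\in(0,1)$. After rescaling $d$, we may assume that all nonzero distances are at least $1/\eta$. Choose labels with $v_1=\underline v$ such that every ordered pair of distinct points occurs as $(v_k,v_{k+1})$ for some $k<K$. Choose the heights and $W_0$ so that
\[
z_{k+1}-z_k=\lceil d(v_k,v_{k+1})\rceil+3,\qquad W_0\ge5\operatorname{diam}(M)/\eta .
\]
Apply Proposition \ref{Prop.key}, and define $E$ by \eqref{eq.E}. For $a\in\LIP(M,\underline v)$ we have $\lambda(a)\le(1+\eta)L_a$. Thus $\|E\|\le1+\eta$.

\textit{Step 2.} For $v\in M$, let $k(v)$ be the least index with label $v$, and put
\[
RF(v):=\E\,g_{k(v)}[F].
\]
Then $RF(\underline v)=0$, and $RE=\operatorname{id}$ by Lemma \ref{Lm.E}. In \eqref{eq.g}, the mean of $\partial_3F$ is a multiple of the difference of the means of $F$ over two faces of $Q$. So $RF(v)=\int F\,d\sigma_v$ for a measure $\sigma_v$ of the required kind.

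\textit{Step 3.} Let $L_F\le1$ and $v\ne w$. Put $\ell:=\lceil d(v,w)\rceil+3$ and $\bar\zeta:=\E\fint_Q\partial_3F$. If $(v_k,v_{k+1})=(v,w)$, then
\[
\Bigl|g_{k+1}[F]-g_k[F]+\ell\fint_Q\partial_3F\Bigr|=\frac{|F(p_{k+1})-F(p_k)|}{r_Q}\le\ell.
\]
Taking expectations and using Proposition \ref{Prop.key}, we get
\[
|RF(w)-RF(v)+\ell\bar\zeta|\le\ell+2\eta .
\]
The same inequality holds with $v$ and $w$ interchanged. The two together eliminate $\bar\zeta$ and give
\[
|RF(w)-RF(v)|\le\ell+2\eta\le d(v,w)+6\le(1+6\eta)\,d(v,w).
\]
Hence $\|E\|\|R\|\le(1+\eta)(1+6\eta)$, which is at most $1+\epsilon$ for small $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Ca1}]
Since $\R^3$ is a $1$-Lipschitz retract of $\R^n$, it suffices to treat $n=3$ in the statements about $\F$ and $\mathcal P_1$. The operator $R^*$ sends $\delta_v$ to $\sigma_v\in\F(\R^3)$, and $E^*R^*=\operatorname{id}$. So $\F(M)$ factors through $\F(\R^3)$ with constant $1+\epsilon$, and
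\[
\|E\|^{-1}d(v,w)\le\|\sigma_v-\sigma_w\|\le\|R\|\,d(v,w).
\]
With $\sigma:=\sum_v|\sigma_v|$, the probability measures $(\sigma+\sigma_v)/\sigma(\R^3)$ give the embedding in (1).

The first claim of (2) follows from Lemma \ref{Lm.GK}. In particular, the spaces $l_\infty^k$ embed uniformly into $\F(\R^n)$, which excludes finite cotype. These copies consist of measures of mass zero on $[0,1]^n$. On such measures the norms of $\F(\R^n)$ and $C^1([0,1]^n)^*$ are equivalent, as one sees by mollifying Lipschitz functions.
\end{proof}

\section{Proof of the second main result}

\begin{proof}[Proof of Theorem \ref{Th2}]
\textit{Step 1.} Let $Z$ be a separable Banach space, and let $Z_1\subset Z_2\subset\dots$ be finite-dimensional subspaces with dense union. Fix pairwise disjoint cubes $Q_j\subset(0,1)^3$. We combine the adjoint of the factorization in Lemma \ref{Lm.GK} with Theorem \ref{Th1}, rescaled to $Q_j$. This gives operators
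\[
E_j:Z_j^*\to\LIP(\R^3,0),\qquad R_j:\LIP(\R^3,0)\to Z_j^*
\]
with $R_jE_j=\operatorname{id}$, $\|E_j\|\le1$ and $\|R_j\|\le1+1/j$. The functions in the range of $E_j$ vanish outside $Q_j$, and $R_jF$ depends only on $F|_{Q_j}$.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and put
\[
Ez^*:=\sum_jE_j(z^*|_{Z_j}),\qquad (RF)(z):=\lim_{j\to\mathcal U}(R_jF)(z),\quad z\in\bigcup_jZ_j.
\]
The summands have disjoint supports, so all partial sums are $\|z^*\|$-Lipschitz. Thus $\|E\|\le1$. The functional $RF$ extends to $Z$, and $\|R\|\le1$. Since $R_jEz^*=z^*|_{Z_j}$, we have $RE=\operatorname{id}$. This proves (1). The same argument applies to $\LIP([0,1]^3,0)$.

\textit{Step 2.} Call the dual of a separable space \textit{universal} if the dual of every separable space factors through it. Let $\iota:[0,1]^3\to\Y$ be a bi-Lipschitz embedding. Extending the coordinates of $\iota^{-1}$ and truncating them gives a Lipschitz left inverse of $\iota$. Hence $\LIP([0,1]^3,0)$ factors through $\LIP(\Y,\iota(0))$, and the latter space is universal by Step 1.

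By Enflo's theorem \cite{En}, some separable reflexive space fails the approximation property. This property passes to complemented subspaces, so every universal space fails it.

\textit{Step 3.} It remains to show that any two universal spaces $A$ and $B$ are isomorphic. We use Pe{\l}czy\'nski's decomposition method. The space $D:=l_\infty(A\oplus B)$ is the dual of a separable space, so $A\simeq D\oplus A'$ for some $A'$. Also $D\simeq D\oplus D\simeq D\oplus A$. Hence
\[
A\simeq D\oplus D\oplus A'\simeq D\oplus A\simeq D.
\]
In the same way $B\simeq D$.
\end{proof}

\section{Proof of the third main result}

\begin{proof}[Proof of Theorem \ref{Th3}]
\textit{Step 1. A Lipschitz graph.} Fix $N\in\mathbb N$. Identify $M$ with $\{0,1\}^N$, let $a:M\to\R^N$ be the inclusion, and put $W_0:=\lceil50\sqrt N\rceil$. Choose the labels so that $(v_{2j-1},v_{2j})$ runs once through $M\times M$. Choose the heights so that
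\[
z_{2j}-z_{2j-1}=3,\qquad z_{2j+1}-z_{2j}=W_0.
\]
Apply Proposition \ref{Prop.key} with $\eta:=1/(2+\sqrt N)$. By Lemma \ref{Lm.E}, the map $\Phi:=Ea$ is $(1+\sqrt N)$-Lipschitz. Let $\Gamma\subset\R^{3+N}$ be its graph.

\textit{Step 2. The graph is doubling with an absolute constant.} Let $B\subset\R^3$ be a ball of radius $t$. Call $Q\in\mathcal Q$ \textit{large} if $r_Q\sqrt N\ge t/20$. We have $|\varphi_Q^a|\le r_Q\sqrt N$, and $r_Q$ decreases at least by a factor $2$ from a cube to its child. So the cubes that are not large contribute at most $t/10$ to $\Phi$ at any point.

If $Q$ is large, then $2t<W_0r_Q$. If in addition $B$ meets the support of $\varphi^a_Q$, then $B\subset Q$. The cubes with these two properties therefore form a chain. All their summands, except that of the smallest cube, are constant on $B$.

In the coordinates of the smallest cube, $B$ has diameter less than $W_0$. On such a set, the function $b$ in \eqref{eq.phi} involves at most four of the vectors $a(v)$, and $c$ involves at most two. Consequently, the part of $\Gamma$ above $B$ lies within $t/10$ of an affine subspace of dimension at most $9$. Under orthogonal projection onto this subspace, its $t/2$-separated subsets remain $3t/10$-separated. A volume estimate in $\R^9$ proves the claim.

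\textit{Step 3. Pairs that Lipschitz functions barely separate.} Put $\widehat p_k:=(p_k,\Phi(p_k))\in\Gamma$. By Lemma \ref{Lm.E},
\begin{equation}\label{eq.dist}
|\widehat p_{2j}-\widehat p_{2j-1}|=r_Q\sqrt{9+|v_{2j}-v_{2j-1}|^2}.
\end{equation}
Let $h$ be $1$-Lipschitz on $\R^{3+N}$, and put $F(\xi):=h(\xi,\Phi(\xi))$. Then $L_F\le2+\sqrt N$. Since $\Phi$ is constant on $\partial Q$, we have $|\fint_Q\partial_3F|\le1$.

Write $g_k:=g_k[F]$ and $\Theta:=\max\{|g_k-g_{k'}|:v_k=v_{k'}\}$. Proposition \ref{Prop.key} gives $\E\Theta\le1$. By \eqref{eq.g},
\begin{equation}\label{eq.compare}
\Bigl|g_{2j}-g_{2j-1}-\frac{h(\widehat p_{2j})-h(\widehat p_{2j-1})}{r_Q}\Bigr|\le3.
\end{equation}
Put $g(v):=g_{k(v)}$, where $k(v)$ is the least index with label $v$. For $v\ne w$, formulas \eqref{eq.dist} and \eqref{eq.compare} yield
\[
|g(v)-g(w)|\le|v-w|+6+2\Theta\le(7+2\Theta)|v-w|.
\]
Now let $j$ be uniform and independent of all other choices. Lemma \ref{Lm.cube} and \eqref{eq.compare} give
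\begin{equation}\label{eq.small}
\E\frac{|h(\widehat p_{2j})-h(\widehat p_{2j-1})|}{r_Q}\le\E\bigl(4(7+2\Theta)N^{1/4}+2\Theta+3\bigr)\le41N^{1/4}.
\end{equation}
On the other hand, Lemma \ref{Lm.cube} and \eqref{eq.dist} give
\begin{equation}\label{eq.large}
\E\frac{|\widehat p_{2j}-\widehat p_{2j-1}|}{r_Q}\ge\frac{\sqrt N}2 .
\end{equation}

\textit{Step 4. A finite sequence.} The only continuous random parameters are $s_1,s_2$. Rounding them to a fine grid preserves \eqref{eq.large}, and changes the left side of \eqref{eq.small} by at most $1$, uniformly in $h$. We obtain finitely many pairs $\xi_i,\xi_i'\in\Gamma$ and weights $\rho_i>0$ such that
\[
\sum_i\rho_i|\xi_i-\xi_i'|\ge\frac{\sqrt N}2,\qquad\sum_i\rho_i|h(\xi_i)-h(\xi_i')|\le42N^{1/4}\quad\text{whenever }L_h\le1.
\]
Given $n\in\mathbb N$, form the sequence that jumps $\lceil n\rho_i\rceil$ times between $\xi_i$ and $\xi'_i$, for each $i$ in turn. Its variation is at least $n\sqrt N/2$. The variation of $h$ along it is at most $42nN^{1/4}+O(1)$, uniformly in $h$.

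Rescale this sequence so that its variation is $1$. For large $n$ its diameter is as small as we wish, and every $1$-Lipschitz function has variation at most $85N^{-1/4}$ along it. Its range is doubling with the constant from Step 2.

\textit{Step 5. Conclusion.} Fix a unit vector $e\in l_2$. For each $\nu\in\mathbb N$, take a sequence from Step 4 with $85N^{-1/4}\le2^{-\nu}$ and diameter less than $2^{-\nu-3}$. Place an isometric copy of it in the ball with center $2^{-\nu}e$ and radius $2^{-\nu-3}$. Concatenate these sequences into one sequence $(y_k)$, which tends to $0$. Let $\Y:=\{0\}\cup\{y_k:k\in\mathbb N\}$.

The set $\Y$ is compact. To see that it is doubling, consider a ball of radius $t$. The pieces with $2^{-\nu}\le t/8$, together with $0$, form a set of diameter less than $t/2$. The ball meets at most seven of the other pieces, and these are uniformly doubling.

Put $u:=y_k$ on $[1-\frac1k,1-\frac1{k+1})$ and $u(1):=0$. Each piece contributes $1$ to the variation of $u$, which is therefore infinite. Any Lipschitz function $h$ on $\Y$ extends to $l_2$ with the same constant, so the $\nu$th piece contributes at most $2^{-\nu}L_h$ to the variation of $h\circ u$. The jumps between consecutive pieces have summable lengths. Hence $h\circ u$ has bounded variation.
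\end{proof}

\end{document}
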